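\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\eps}{\epsilon}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
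\newcommand{\curl}{\mathop{\mathrm{curl}}\nolimits}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1: }{\it #2.}}

\begin{document}

\title{Symmetry breaking and nearly anomalous dissipation\\
for viscous vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gallay and \v{S}ver\'ak proved that a circular vortex filament generates a
unique axisymmetric swirl-free solution of the Navier-Stokes equations in
$\R^3$. We show that this viscous vortex ring is unstable at high Reynolds
number $\Rey$, while its core is still thin. For any $\alpha>0$ and any $N$,
a smooth force of size $\Rey^{-N}$ in $C^N$ can break the axial symmetry,
multiply the total vorticity by $\Rey^{1/2-\alpha}$, and make the flow
dissipate an energy $\Rey^{-\alpha}$ within a bounded number of advection
times. The unforced ring dissipates at most $\Rey^{-1+\alpha}$ during the
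same period. As a consequence, the equations linearized at the unforced ring
amplify some perturbations by more than any power of $\Rey$. The proof
combines an expansion of the ring to arbitrary order, the elliptical
instability of its core, Arnold's quadratic form, and strongly nonlinear
geometric optics.
\end{abstract}

\section{Introduction}\label{sec1}

A vortex ring produced at high Reynolds number does not simply fade away. It
travels for some time as an axisymmetric flow, then develops azimuthal waves
\cite{WS}, and eventually becomes turbulent. The accepted explanation, due to
Widnall, Bliss and Tsai \cite{WBT}, see also \cite{MS,WT}, is that the ring
strains its own core. If the circulation is $\Gamma$, the radius $\bar r$ and
the core thickness $\eps\bar r$, the streamlines inside the core are slightly
elliptical, and short waves grow at a rate of order
\begin{equation}\label{rate}
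  \frac{\Gamma}{\bar r^2}\,\log\frac1\eps\,.
\end{equation}
This picture comes from formal asymptotic calculations for steady inviscid
rings.

In a fluid of viscosity $\nu>0$, the canonical vortex ring is the solution
whose initial vorticity is a circular filament. Its core has thickness
$\sqrt{\nu t}$, and it depends, up to symmetries, only on the Reynolds number
$\Rey=\Gamma/\nu$. It was constructed by Feng and \v{S}ver\'ak \cite{FS}, and
Gallay and \v{S}ver\'ak \cite{GS1} proved that it is unique among
axisymmetric flows without swirl. The same authors later showed \cite{GS2}
that it keeps a Gaussian core and obeys the Kelvin-Saffman law during
$\Rey^\sigma$ advection times, for some small $\sigma>0$, and conjectured
that $\sigma$ can be taken close to $1$. Both papers ask what happens when
the symmetry is not imposed, and \cite{GS2} points to the waves observed in
\cite{WS} as a possible obstruction. For general filaments the available
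results concern short times at fixed Reynolds number \cite{BGH}, or small
Reynolds numbers \cite{GM,FIV}. Our purpose is to prove that the viscous ring
is indeed unstable when $\Rey\gg1$, and to follow the instability until the
dissipation is almost that of a turbulent flow.

We consider the Navier-Stokes equations with an external force,
\begin{equation}\label{NS}
  \partial_t u+(u\cdot\nabla)u+\nabla p\,=\,\nu\Delta u+f\,,\qquad
  \div u\,=\,0\,,\qquad x\in\R^3\,,
\end{equation}
and we choose units so that $\Gamma=\bar r=1$. Then $\Rey=1/\nu$, the
advection time $\bar r^2/\Gamma$ equals $1$, and the diffusion time
$\bar r^2/\nu$ equals $1/\nu$. We denote by $\bar u$ the viscous vortex ring,
which solves \eqref{NS} with $f=0$. The a priori estimates recalled in
Section~\ref{sec21} give, with a universal constant $C$,
\begin{equation}\label{laminar}
  \|\curl\bar u(t)\|_{L^1(\R^3)}\,\le\,2\pi\,,\qquad
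  \nu\|\nabla\bar u(t)\|_{L^2(\R^3)}^2\,\le\,C\nu\,(\nu t)^{-3/2}\,,
  \qquad t>0\,.
\end{equation}
If $u$ is a vector field, we write $u^\sharp$ for the difference between $u$
and its average over all rotations about the axis of the ring. Thus
$\|u^\sharp\|_{L^2}$ is the distance from $u$ to the axisymmetric fields.

\begin{thm}\label{main}
Fix $\alpha\in(0,1)$ and $N\in\N$. There exist $\sigma_0<1$ and, for each
$\sigma\in(\sigma_0,1)$, constants $K,\nu_0>0$ with the following property.
Let $0<\nu<\nu_0$ and $t_0=\nu^{-\sigma}$. There are a time
$T\in(t_0,t_0+K]$, a smooth force $f$ on $\R^3\times[0,T]$, and a smooth
solution $u$ of \eqref{NS} on $\R^3\times(0,T]$, with finite energy for
$t>0$, such that $f=0$ and $u=\bar u$ for all sufficiently small times,
\begin{equation}\label{force}
  \|f(t)\|_{L^2}+\sum_{i+j\le N}\|\partial_t^i\nabla^jf(t)\|_{L^\infty}
  \,\le\,\nu^N(\nu t)^N\,,\qquad 0\le t\le T\,,
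\end{equation}
and
\begin{equation}\label{response}
  \|u^\sharp(T)\|_{L^2}\,\ge\,\nu^\alpha\,,\qquad
  \|\curl u(T)\|_{L^1}\,\ge\,\nu^{-\frac12+\alpha}\,,\qquad
  \nu\int_{t_0}^T\|\nabla u(t)\|_{L^2}^2\dd t\,\ge\,\nu^\alpha\,.
\end{equation}
\end{thm}

The theorem has a consequence in which no force appears. For $0<t'<t$, let
$\Sigma(t,t')$ be the solution operator of the Navier-Stokes equations
linearized at $\bar u$, acting on divergence-free fields in $L^2(\R^3)$.

\begin{cor}\label{lin-cor}
For any $L>0$ and any sufficiently small $\nu>0$, there exist times
$0<t'<t<1/\nu$ such that
\[
  \|\Sigma(t,t')\|_{L^2\to L^2}\,\ge\,\Bigl(\Rey\cdot\frac{t}{t'}\Bigr)^L\,.
\]
\end{cor}

We add some remarks on these statements and on related work.

\medskip{\bf 1.} The solution $u$ is determined by $f$, since it coincides
with $\bar u$ up to some positive time and is smooth with finite energy
afterwards. At time $T$ the aspect ratio $\sqrt{\nu T}\approx
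\nu^{(1-\sigma)/2}$ is still small. If $\sigma_0$ is close enough to $1$,
\eqref{laminar} shows that $\bar u$ dissipates at most $\nu^{1-\alpha}$
during $[t_0,T]$. So the force raises the dissipation by a factor
$\Rey^{1-2\alpha}$. The kinetic energy at time $t_0$ is $\cO(\log\Rey)$,
hence the first and last inequalities in \eqref{response} would be false
with $\alpha<0$.

\smallskip{\bf 2.} Since $N$ is arbitrary, the effect cannot be attributed
to algebraic transient growth. It follows that the long-time description of
the ring conjectured in \cite{GS2}, which is expressed in an $L^1$ norm of
the vorticity, cannot be stable under three-dimensional perturbations of any
polynomial size. Letting $\alpha\to0$ and $N\to\infty$ slowly as $\nu\to0$,
one obtains forces that are $\cO(\nu^\infty)$ with all their derivatives and
produce a dissipation $\nu^{o(1)}$. For comparison, the examples of anomalous
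dissipation in \cite{BD,Ck} dissipate a fixed amount of energy, but they use
forces of order one to drive a specially designed flow. Here the flow is
prescribed, and the energy comes from the ring itself.

\smallskip{\bf 3.} The linear mechanism is the elliptical instability of
Pierrehumbert \cite{Pi} and Bayly \cite{Ba}, in the form given by Waleffe
\cite{Wa}. Short-wave criteria for inviscid flows are due to Friedlander and
Vishik \cite{FV} and to Lifschitz and Hameiri \cite{LH1}, who applied them to
steady rings with swirl \cite{LH2}; see also \cite{Da}. Inviscid vortex
columns with axial flow are shown to be nonlinearly unstable in \cite{AO},
whereas the straight Gaussian column has no unstable eigenvalue \cite{GSm}.
These results concern steady Euler flows. The viscous ring is unsteady and
singular at $t=0$, its instability is slower than the rotation of its core by
a factor $\eps^2\log(1/\eps)$, and viscosity removes the shortest waves.

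\smallskip{\bf 4.} Several ideas in the proof are borrowed. The expansion of
the ring extends to all orders that of \cite{GS2}, as was done in \cite{DG}
for the vortex dipole. The use of Arnold's quadratic form near a Gaussian
vortex comes from \cite{GS3,GS2}. High-order approximations of unstable
solutions go back to Grenier \cite{Gr}, and oscillations whose phase is
carried by an unknown mean flow to \cite{MPP} and to Cheverry \cite{Ch}.
Letting the background flow amplify a very small short wave, and treating the
remainder as a force, is also the principle of recent constructions of
singular solutions, beginning with \cite{CM}.

\smallskip{\bf 5.} Some questions are not settled here. We do not decide
whether $\bar u$ is unique among three-dimensional solutions at fixed
viscosity, which is asked in \cite{GS1}. Our perturbation is a force, and we
do not show that a deformation of the initial circle has the same effect. The
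deviation is very large in terms of vorticity, but in the energy norm we
reach only $\nu^\alpha$ and not a fixed constant. Finally, we expect the
instability to appear much earlier than our value of $\sigma_0$ indicates.

\medskip The paper is organized as follows. In Section~\ref{sec2} we
construct axisymmetric approximate solutions of arbitrary order, compute the
ellipticity of their core, and connect them to $\bar u$ near $t=0$ by means
of the uniqueness theorem of \cite{GS1}. Section~\ref{sec3} contains two
linear estimates in the core at time $t_0$: short three-dimensional waves
grow exponentially at the rate \eqref{rate}, while axisymmetric perturbations
grow at most polynomially. In Section~\ref{sec4} we use both facts to
construct a wave of amplitude $\nu^{\alpha/4}$ and wavelength almost
$\nu^{1/2}$, together with the mean flow that it induces. The vorticity of
this wave is much larger than that of the ring, but its self-interaction is
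weak because it is transverse. The properties of some linear operators are
proved in the appendix, Section~\ref{sec5}.

Throughout, $\chi:[0,\infty)\to[0,1]$ is a smooth function equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$.

\section{The axisymmetric ring to arbitrary order}\label{sec2}

\subsection{Known results and self-similar variables}\label{sec21}

Let $(r,\theta,z)$ be cylindrical coordinates and let $\Omega$ be the
half-plane $\{r>0\}$ with measure ${\rm d}r\dd z$. For an axisymmetric flow
without swirl, $\curl u=\omega e_\theta$, $u_r=-\partial_z\psi/r$,
$u_z=\partial_r\psi/r$, and the unforced equations become
\begin{equation}\label{omeq}
  \partial_t\omega+\Bigl\{\psi,\frac{\omega}{r}\Bigr\}\,=\,
  \nu\Bigl(\partial_r^2\omega+\partial_z^2\omega+\partial_r\frac\omega r\Bigr)\,,
  \qquad \{\psi,g\}=\partial_r\psi\,\partial_zg-\partial_z\psi\,\partial_rg\,.
\end{equation}
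We use the following results, all of which are stated in \cite{GS1}.

\begin{thm}[\cite{FS,GS1}]\label{known}
Equation \eqref{omeq} has exactly one mild solution
$\bar\omega\in C^0((0,\infty),L^1(\Omega)\cap L^\infty(\Omega))$ that is
bounded in $L^1(\Omega)$ and converges weakly to $\delta_{(1,0)}$ as $t\to0$.
It is positive, and
\[
  \int_\Omega\bar\omega\le1\,,\qquad \int_\Omega r^2\bar\omega=1\,,\qquad
  \|\bar\omega/r\|_{L^\infty}\le C(\nu t)^{-3/2}\,,\qquad
  \|\bar u\|_{L^\infty}\le C(\nu t)^{-3/4}\,,
\]
where $C$ is universal. For any mild solution that is bounded in
$L^1(\Omega)$, the $L^1$ norm is nonincreasing, and
$\|\partial_t^i\nabla^ju(t)\|_{L^\infty}\le Ct^{-i-(j+1)/2}$, where $C$
depends only on $i,j,\nu$ and on the $L^1$ bound.
\end{thm}

Estimates \eqref{laminar} follow by H\"older's inequality. The stream
function is
\[
  \psi(r,z)=\frac1{2\pi}\int_\Omega\sqrt{rr'}\,
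  F\Bigl(\frac{(r-r')^2+(z-z')^2}{rr'}\Bigr)\omega(r',z')\dd r'\dd z'\,,
  \quad F(s)=\int_0^{\pi/2}\frac{\cos2\varphi\dd\varphi}{\sqrt{\sin^2\varphi+s/4}}\,.
\]
By the classical expansion of the complete elliptic integrals,
$F(s)=F_1(s)\log(8/\sqrt s)+F_0(s)$, where $F_0,F_1$ are analytic near $s=0$
and $F_1(s)=1+3s/16+\cO(s^2)$.

Given a vertical position $\bar z(t)$ with $\bar z(0)=0$, we set
\[
  \eps=\sqrt{\nu t}\,,\quad \beta=\log\frac1\eps\,,\quad
  X=(R,Z)=\frac{(r-1,\,z-\bar z(t))}{\eps}\,,\quad \rho=1+\eps R\,,\quad
  \omega=\frac{\eta(X,t)}{\eps^2}\,.
\]
Then $\psi=\cG\eta$, where $\cG$ is a symmetric integral operator that
commutes with $\partial_Z$. For $|X|,|X'|\le3\eps^{-1/2}$ its kernel is
\begin{equation}\label{kernel}
  \bigl(\beta-\log|X-X'|\bigr)K_1(\eps X,\eps X')+K_0(\eps X,\eps X')\,,
\end{equation}
where $K_0,K_1$ are smooth near the origin and
\begin{equation}\label{K1}
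  2\pi K_1\,=\,1+\frac\eps2(R+R')+\frac{\eps^2}{16}
  \bigl((R-R')^2+3(Z-Z')^2\bigr)+\cdots\,.
\end{equation}
Let $\cS_*$ be the space of smooth functions on $\R^2$ all of whose
derivatives grow at most polynomially. Taylor's formula gives an expansion
$\cG\sim\sum_j\eps^j\cG_j$. Each $\cG_j$ is affine in $\beta$, maps the
Schwartz class into $\cS_*$, and commutes with the reflection $Z\mapsto-Z$.
Up to an additive constant, $\cG_0\eta$ is the Newtonian potential
$\cN\eta=-\frac1{2\pi}\log|\cdot|*\eta$. If $\eta$ is bounded in the Schwartz
class and supported in $|X|\le2\eps^{-1/2}$, every derivative of the
remainder after order $J$ is $\cO(\beta\eps^{J+1}(1+|X|)^C)$ for
$|X|\le3\eps^{-1/2}$. To see this, take $X-X'$ as integration variable before
differentiating.

With $\lambda=\eps\,\bar z'(t)$, equation \eqref{omeq} becomes
$\eps^{-4}\cR=0$, where
\begin{equation}\label{Rdef}
  \cR=\Bigl\{\Psi,\frac\eta\rho\Bigr\}+\nu\Bigl(t\partial_t\eta-\cL\eta
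  -\eps\,\partial_R\frac\eta\rho\Bigr)\,,\qquad
  \Psi=\cG\eta-\lambda\Bigl(R+\frac{\eps R^2}2\Bigr)\,.
\end{equation}
Here the bracket is taken in $(R,Z)$, and $\cL=\Delta_X+\frac12X\cdot\nabla+1$.

\subsection{The operators linearized at the Gaussian vortex}\label{sec22}

Let $G=\frac1{4\pi}e^{-|X|^2/4}$ and $\Psi_0=\cN G$. Then
$\nabla\Psi_0=-\varpi_0X$ and $\nabla G=m_0^2\nabla\Psi_0$, where
\[
  \varpi_0=\frac{1-e^{-|X|^2/4}}{2\pi|X|^2}\,,\qquad
  m_0=\Bigl(\frac{G}{2\varpi_0}\Bigr)^{1/2}\,.
\]
If $\vartheta$ is the polar angle in $\R^2$, the linearized Euler operator is
\[
  \Lambda\eta\,=\,\{\Psi_0,\eta\}+\{\cN\eta,G\}\,=\,
  -\varpi_0\,\partial_\vartheta\bigl(\eta-m_0^2\cN\eta\bigr)\,.
\]
We set $\cZ=G\cS_*$. We let $\cY^k$ be the space of all $\eta$ such that
$X^\gamma\partial^{\gamma'}\eta\in L^2(G^{-1}{\rm d}X)$ for
$|\gamma|+|\gamma'|\le k$, and $\cY=\bigcap_k\cY^k\supset\cZ$. Finally,
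$\Pi\eta$ denotes the sum of the angular mean of $\eta$ and of the linear
combination of $\partial_RG,\partial_ZG$ that has the same first moments as
$\eta$. The projection $\Pi$ commutes with $\cL$. The facts below are
essentially known \cite{GW,GS3,GS2,DG}, and short proofs are given in
Section~\ref{sec5}.

\begin{lem}\label{op-lem}
\emph{(a)} On the functions in $L^2(\R^2)$ with zero angular mean, the
operator $H_0=1-m_0\cN m_0$ is a nonnegative compact perturbation of the
identity. Its kernel is spanned by $m_0\partial_R\Psi_0$ and
$m_0\partial_Z\Psi_0$.

\emph{(b)} One has $\Pi\Lambda=\Lambda\Pi=0$, and $\Lambda$ is a bijection of
$(1-\Pi)\cZ$.

\emph{(c)} For $j\ge1$, the operator $j/2-\cL$ is a bijection of $\cZ$.

\emph{(d)} For $j\ge1$ and $\nu\in(0,1]$, the operator
$\Lambda+\nu(j/2-\cL)$ is a bijection of $\cY$, and the norm of its inverse
in $\cY^k$ is $\cO(\nu^{-k-1})$.
\end{lem}

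\subsection{The approximate solution}\label{sec23}

\begin{prop}\label{app-prop}
There exist polynomials in $\beta$, denoted $\lambda_j$, $\eta_{j0}$,
$\eta_j$ for $j\ge1$, with the following properties. The coefficients of
$\lambda_j$ are real numbers, and those of $\eta_{j0}$ belong to $\cZ$ and are
even in $Z$; neither depends on $\nu$. The degree of $\eta_j$ is bounded
independently of $\nu$, and $\eta_j=\eta_{j0}+\cO(\nu)$ coefficientwise in
$\cY$. For any $J\ge2$, the choice
\[
  \eta=\chi(\eps^{1/2}|X|)\Bigl(G+\sum_{j=1}^J\eps^j\eta_j\Bigr)\,,\qquad
  \lambda=\sum_{j=1}^J\eps^j\lambda_j
\]
gives, for small $\eps$ and uniformly in $\nu\in(0,1]$,
\begin{equation}\label{Rest}
  |(t\partial_t)^i\partial_X^\gamma\cR|\,\le\,C_{i,\gamma,J}\,\eps^Je^{-|X|^2/10}\,.
\end{equation}
If $\eta_*$ is defined like $\eta$ with $\eta_{j0}$ in place of $\eta_j$, and
$\Psi_*=\cG\eta_*-\lambda(R+\eps R^2/2)$, then $\{\Psi_*,\eta_*/\rho\}$
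satisfies the same bound.
\end{prop}

\begin{proof}
We first look for a formal series
$\eta=G+\sum_{j\ge1,\,l\ge0}\eps^j\nu^l\eta_{jl}$ whose terms are polynomials
in $\beta$ with coefficients in $\cZ$. Put $\cL_j=\frac12(j-\partial_\beta)-\cL$.
Since $\partial_\beta$ is nilpotent on polynomials of bounded degree, $\cL_j$
is invertible by Lemma~\ref{op-lem}(c). The coefficient of $\eps^j\nu^l$ in
$\cR$ vanishes if
\begin{equation}\label{hier}
  \Lambda\eta_{j0}-\lambda_j\partial_ZG=Q_{j0}\,,\qquad
  \Lambda\eta_{jl}+\cL_j\eta_{j,l-1}=Q_{jl}\quad(l\ge1)\,,
\end{equation}
where $Q_{jl}$ has coefficients in $\cZ$ and depends only on the terms of
order $j'<j$ in $\eps$. We prove by induction on $j$ that \eqref{hier} has a
solution for which $\eta_{jl}$ has parity $(-1)^l$ in $Z$. The bracket
reverses this parity and the viscous terms preserve it, so $Q_{jl}$ has
parity $(-1)^{l+1}$. In particular $Q_{j0}$ is odd, hence $\Pi Q_{j0}$ is a
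multiple of $\partial_ZG$, and this determines $\lambda_j$. For $l\ge1$ we
set $\Pi\eta_{j,l-1}=\cL_j^{-1}\Pi Q_{jl}$. The components
$(1-\Pi)\eta_{jl}$ are then given, successively in $l$, by
Lemma~\ref{op-lem}(b). All these terms have the required parity.

We now keep the $\lambda_j$, and define $\eta_j$ so that the coefficient of
$\eps^j$ in $\cR$ vanishes exactly. The equation has the form
$(\Lambda+\nu\cL_j)\eta_j=\lambda_j\partial_ZG+Q_j$, where $Q_j$ depends on
the lower order terms, and it is solved by Lemma~\ref{op-lem}(d). We claim
that $\eta_j\sim\sum_l\nu^l\eta_{jl}$ in $\cY$ as $\nu\to0$. If this holds for
all $j'<j$, then $\Lambda+\nu\cL_j$ applied to
$\eta_j-\sum_{l\le l'}\nu^l\eta_{jl}$ is $\cO(\nu^{l'+1})$ in $\cY$. The
inverse loses a fixed power of $\nu$ in each $\cY^k$, and $l'$ is arbitrary,
so the claim follows.

After truncation at order $J$, the remaining terms in $\cR$ are
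$\cO(\eps^{J+1}\beta^C)$ times polynomially growing multiples of derivatives
of elements of $\cY$. These decay like $e^{-|X|^2/8}$, so the cut-off
contributes $\cO(\eps^\infty)$, and \eqref{Rest} holds. The last assertion
follows in the same way from the equations with $l=0$.
\end{proof}

We denote by $u^J$ the velocity field with vorticity $\eps^{-2}\eta\,e_\theta$.
It solves \eqref{NS} with the force $f^J$ obtained from
$\eps^{-4}\cR\,e_\theta$ by the Biot-Savart law. As $\bar z'=\cO(\beta)$, each
derivative in $x$ or $t$ costs at most $\eps^{-2}$. Hence, uniformly in $\nu$,
\begin{equation}\label{fJ}
  \|\partial_t^if^J(t)\|_{H^k(\R^3)}\,\le\,C\eps^{J-c_{ik}}\,,
\end{equation}
where the exponent $c_{ik}$ does not depend on $J$.

The next lemma is the source of the instability.

\begin{lem}\label{strain-lem}
For small $\eps$, the function $\Psi_*$ has a unique critical point $X_c$ in
the unit disc. One has $X_c=\cO(\eps)$, $\partial_R\partial_Z\Psi_*(X_c)=0$,
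and
\[
  (\partial_R^2-\partial_Z^2)\Psi_*(X_c)\,=\,c_0\,\beta\eps^2+\cO(\eps^2)\,,
\]
where $c_0\ne0$ is a universal constant.
\end{lem}

\begin{proof}
Up to an additive constant,
$\Psi_*=\Psi_0+\eps\Psi_1+\eps^2\Psi_2+\cO(\eps^3\beta^C)$ with all
derivatives on bounded sets. By \eqref{K1}, the only term of $Q_{10}$ that
contains $\beta$ is $-\frac{\beta}{4\pi}\partial_ZG$. Thus
$\lambda_1=\frac\beta{4\pi}+{\rm const}$. Moreover $Q_{10}$ and
$Q_{11}=\partial_RG$ are odd in $X$. It follows that $\eta_{10}$ and $\Psi_1$
are odd in $X$ and independent of $\beta$. The critical point therefore
satisfies $X_c=\cO(\eps)$, and it lies on the line $Z=0$ because $\Psi_*$ is
even in $Z$. The Hessian of $\Psi_0+\eps\Psi_1$ at $X_c$ differs by
$\cO(\eps^2)$ from that of $\Psi_0$ at the origin, which is a multiple of the
identity.

It remains to study the angular mode $2$ of
\[
  \Psi_2=\cN\eta_{20}+\cG_1\eta_{10}+\cG_2G-\lambda_2R-\tfrac12\lambda_1R^2\,.
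\]
By \eqref{K1}, and since $\eta_{10}$ has zero integral, the part of
$\cG_1\eta_{10}+\cG_2G-\frac12\lambda_1R^2$ that depends on $\beta$ is
$\frac{3\beta}{32\pi}(Z^2-R^2)$ plus a constant. The mode $2$ of $\eta_{20}$
and that of $\Psi_2$ are thus affine in $\beta$. Their coefficients of
$\beta$, say $\hat\eta$ and $\hat\Psi$, satisfy
\[
  \hat\Psi=\cN\hat\eta+\frac3{32\pi}(Z^2-R^2)\,,\qquad
  \{\Psi_0,\hat\eta\}+\{\hat\Psi,G\}=0\,.
\]
The second relation means that $\hat\eta=m_0^2\hat\Psi$, so
$-\Delta\hat\Psi=m_0^2\hat\Psi$. The first one shows that
$\hat\Psi\not\equiv0$, since $\cN\hat\eta$ decays at infinity. So
$\hat\Psi=\hat\psi(|X|)\cos2\vartheta$, where $\hat\psi$ is a nontrivial
regular solution of a differential equation with indicial roots $\pm2$ at
the origin. Hence $\hat\psi''(0)\neq0$, which proves the lemma.
\end{proof}

\subsection{Comparison with the exact solution}\label{sec24}

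In this subsection the viscosity is fixed, and the constants may depend on it.

\begin{prop}\label{glue-prop}
For any $k\in\N$ there is a number $c_k$, independent of $J$, such that
\[
  \|(\bar u-u^J)(t)\|_{L^2}+\sum_{i+j\le k}
  \|\partial_t^i\nabla^j(\bar u-u^J)(t)\|_{L^\infty}\,=\,\cO(t^{J/2-c_k})
  \qquad\hbox{as }t\to0\,.
\]
\end{prop}

\begin{proof}
The profiles do not depend on $J$, so the estimate holds for $u^{J'}-u^J$
whenever $J'>J$. It is enough to show that $\bar u-u^{J'}$ vanishes at $t=0$
to any prescribed order if $J'$ is large. Since $\eta\to G$ as $t\to0$, the
Biot-Savart law gives $\|\nabla u^{J'}(t)\|_{L^\infty}\le C_0/(\nu t)$ for
small $t$, where $C_0$ is universal. For $\tau>0$, let $u_\tau$ be the global
smooth axisymmetric solution of the unforced equations with
$u_\tau(\tau)=u^{J'}(\tau)$. If $J'$ is large compared to $C_0/\nu$, the
energy estimate and \eqref{fJ} yield, for small $t>\tau$,
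\[
  \|(u_\tau-u^{J'})(t)\|_{L^2}\,\le\,\int_\tau^t\Bigl(\frac t{t'}\Bigr)^{C_0/\nu}
  \|f^{J'}(t')\|_{L^2}\dd t'\,\le\,Ct^{(J'-c_{00})/2}\,.
\]
The vorticities of the $u_\tau$ are uniformly bounded in $L^1(\Omega)$. By
the derivative estimates in Theorem~\ref{known}, a subsequence converges as
$\tau\to0$, locally with all derivatives, to a mild solution that obeys the
same bounds. The last inequality shows that the vorticity of this limit tends
to $\delta_{(1,0)}$ as $t\to0$. By the uniqueness statement in
Theorem~\ref{known}, the limit is $\bar u$. This proves the $L^2$ estimate.
All derivatives of $\bar u$ and $u^{J'}$ are bounded by negative powers of $t$
that do not depend on $J'$, and we conclude by interpolation on
$\R^3\times[t/2,t]$.
\end{proof}

\section{Linear estimates in the core}\label{sec3}

From now on we fix $t_0=\nu^{-\sigma}$, with $\sigma$ close to $1$, and we
freeze
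\[
  \eps=\sqrt{\nu t_0}=\nu^{(1-\sigma)/2}\,,\qquad
  \ell=\log\frac1\nu\,,\qquad J\ge30\,.
\]
We pass to the Galilean frame that moves with velocity $\bar z'(t_0)e_z$. We
measure lengths in units of $\eps$, and use the time $s=(t-t_0)/\eps^2$. In
these {\em core variables} the equations are still \eqref{NS}, with the same
viscosity. The meridian coordinates are again denoted by $X=(R,Z)$, and the
distance to the axis is $\rho/\eps$. We work on an interval $0\le s\le S$
with $S\le\eps^{-3}$.

The viscosity is always assumed to be small, depending on $\sigma$ and $J$,
and constants may depend on these two parameters. Two notations will be
convenient.
\begin{itemize}
\item A function is $\tO(a)$ if each of its derivatives is bounded by
$Ca\ell^C$ for some $C$. Any power of $\ell$ is smaller than any positive
power of $1/\eps$.
\item We write $A\lesssim B$ if $A\le\eps^{-c}B$, where the exponent $c$
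depends only on the number of derivatives involved. {\em In particular $c$
does not depend on $\sigma$ or $J$.}
\end{itemize}

Let $U(s)$, $\bar\Psi(s)$ and $\bar\xi(s)$ be the velocity, the stream
function, and the vorticity divided by $\rho$, of the solution $u^J$ in core
variables. Their frozen inviscid counterparts are
$U_*=\rho^{-1}(-\partial_Z\Psi_*,\partial_R\Psi_*)$, $\Psi_*$ and
$\xi_*=\eta_*/\rho$. As $(t-t_0)/t_0=\nu s$, Proposition~\ref{app-prop} shows
that, for $|X|\le4\ell$, $0\le s\le S$, and $\sigma$ close to $1$,
\begin{equation}\label{frozen}
  U-U_*\,,\quad\nabla(\bar\Psi-\Psi_*)\,,\quad\bar\xi-\xi_*\ =\ \cO(\nu^{1/2})
  \qquad\hbox{with all derivatives}\,.
\end{equation}

\subsection{Geometry of the streamlines}\label{sec31}

\begin{lem}\label{geo-lem}
There are coordinates $Y=X+\tO(\eps)$ on $\{|X|\le4\ell\}$, vanishing at
$X_c$, in which $\Psi_*=\Psi_0(Y)+{\rm const}$. On the invariant disc
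$\cD=\{|Y|\le3\ell\}$, all derivatives of the flow of $U_*$ are $\lesssim1$
for $|s|\le S$. Moreover there is a smooth function of $|Y|^2$ of the form
$m=\chi(|Y|/\ell)\,m_0(Y)(1+\tO(\eps))$ such that
\begin{equation}\label{Arnold-rel}
  \nabla\xi_*\,=\,m^2\nabla\Psi_*+\tO(\eps^J)\qquad\hbox{on }\R^2\,.
\end{equation}
\end{lem}

\begin{proof}
For $|X|\le5\ell$ we have $\Psi_*=\Psi_0+{\rm const}+\tO(\eps)$ and
$\xi_*=G(1+\tO(\eps))$. Write $\Psi_0(X)=\Psi_0(0)-g_0(|X|^2)$, so that
$g_0'=\varpi_0/2>0$. The function $I=g_0^{-1}(\Psi_*(X_c)-\Psi_*)$ equals
$|X|^2+\tO(\eps)$, and it vanishes at $X_c$ together with its gradient. By
Taylor's formula $I=(X-X_c)\cdot Q(X)(X-X_c)$, where $Q=1+\tO(\eps)$ is a
symmetric matrix. We take $Y=Q^{1/2}(X-X_c)$.

In these coordinates $U_*\cdot\nabla=-\varpi\,\partial_\vartheta$, with
$\varpi=\varpi_0(1+\tO(\eps))$. The period $P$ of the orbit through $Y$ is the
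integral of $1/\varpi$ over all rotations of $Y$. It is smooth, and
$PU_*\cdot\nabla=-2\pi(1+\tO(\eps))\partial_\vartheta$. The flow of $PU_*$ is
$1$-periodic, so its derivatives are $\tO(1)$ for all times. The flow of
$U_*$ at time $s$ is that of $PU_*$ at time $s/P(Y)$, and the bound on its
derivatives follows.

Proposition~\ref{app-prop} gives $\partial_\vartheta\xi_*=\tO(\eps^J)$. So
$\xi_*$ differs by $\tO(\eps^J)$ from its angular mean $\hat\xi$ in the
coordinates $Y$. The latter is a smooth function of $|Y|^2$, equal to
$G(Y)(1+\tO(\eps))$. Hence $\nabla\hat\xi=\hat m^2\nabla\Psi_*$ with
$\hat m=m_0(Y)(1+\tO(\eps))$. We set $m=\chi(|Y|/\ell)\hat m$. For
$|Y|\ge\ell$, both sides of \eqref{Arnold-rel} are $\cO(\nu^\infty)$ by the
Gaussian decay.
\end{proof}

\subsection{Axisymmetric perturbations}\label{sec32}

The operator $D=\{\Psi_*,\cdot\}$ is skew-symmetric in $L^2(\cD,{\rm d}X)$
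and commutes with multiplication by $m$. In view of \eqref{Arnold-rel}, the
linearized axisymmetric Euler equation is, up to negligible terms,
\begin{equation}\label{mean-lin}
  \partial_s\zeta+D\bigl(\zeta/\rho-m^2\cG\zeta\bigr)\,=\,g\,,\qquad \zeta(0)=0\,.
\end{equation}
A direct energy estimate would allow growth at a rate much larger than that
of the elliptical instability. The following result excludes this.

\begin{prop}\label{mean-prop}
If $g$ is smooth and supported in $\cD'=\{|Y|\le2\ell\}$, so is the solution
of \eqref{mean-lin}, and
$\sup_{s\le S}\|\zeta\|_{H^j}\lesssim\sup_{s\le S}\|g\|_{H^j}$ for all
$j\ge0$.
\end{prop}

\begin{proof}
Equation \eqref{mean-lin} is a transport equation along $U_*$ for
$\zeta/\rho$, with a bounded nonlocal term supported in $\cD'$. Existence,
smoothness and the support property are therefore clear. We write
$\zeta=\zeta_1+ma$, where
\[
  \partial_s\zeta_1+D(\zeta_1/\rho)=g\,,\qquad
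  \partial_sa+D(Ha-\psi_1)=0\,,\qquad \zeta_1(0)=a(0)=0\,,
\]
with $H=\rho^{-1}-m\,\cG\,m$ and $\psi_1=m\,\cG\zeta_1$. Then
$B:=\sup_s\|\psi_1\|_{H^1}\lesssim\sup_s\|g\|_{L^2}$. Since $\partial_sa$ lies
in the range of $D$, the function $a(s)$ belongs to the space
$\cX\subset L^2(\cD)$ of functions orthogonal to all functions of $\Psi_*$.

\step{1}{Coercivity} The impulse and the vertical translation correspond to
\[
  a_1=m\,(R+\eps R^2/2)\,,\qquad a_2=m\rho\,\partial_Z\Psi_*=-Da_1\,.
\]
Note that $a_2\in\cX$ and $\langle a_1,a_2\rangle=0$. By \eqref{Arnold-rel} we
have $ma_2=\partial_Z\eta_*+\tO(\eps^J)$, and
$\cG\partial_Z\eta_*=\partial_Z\Psi_*$. Therefore
\[
  \tau:=\|Ha_2\|_{L^2}\le\eps^{J-2}\le\eps^{28}\,.
\]
We claim that, with $C$ independent of $\nu$,
\begin{equation}\label{coercive}
  \|a'\|^2\,\le\,C\bigl(\langle Ha',a'\rangle+\langle a',a_1\rangle^2\bigr)
  \qquad\hbox{if }a'\in\cX\hbox{ and }a'\perp a_2\,.
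\end{equation}
Indeed $\int ma'\dd X=0$, so the constant part of the kernel \eqref{kernel}
does not contribute to $\langle Ha',a'\rangle$. In the coordinates $Y$, the
rest of the kernel of $m\,\cG\,m$ converges to that of $m_0\cN m_0$ in
$L^2(\R^4)$ as $\nu\to0$. The Jacobian is $1+\tO(\eps)$, so the angular mean
of $a'$ has norm $o(1)\|a'\|$. Finally $a_1$ and $a_2$ converge in $L^2$ to
$m_0R$ and $m_0\partial_Z\Psi_0$, and no nonzero element of $\ker H_0$ is
orthogonal to both. So \eqref{coercive} follows from Lemma~\ref{op-lem}(a).

\step{2}{The $L^2$ estimate} As $H$ is symmetric and $D$ is skew-symmetric,
\begin{gather*}
  \partial_s\langle Ha,a\rangle=2\langle Ha,D\psi_1\rangle\,,\qquad
  \partial_s\langle a,a_1\rangle=\langle\psi_1,a_2\rangle-\langle a,Ha_2\rangle\,,\\
  \partial_s\langle a,a_2\rangle=\langle Ha-\psi_1,Da_2\rangle\,.
\end{gather*}
Let $a'$ be the component of $a$ orthogonal to $a_2$, and put
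$M=\sup_s\|a\|$ and $M'=\sup_s\|a'\|$. We have $\|H\|\le C\beta$, hence
$S\|H\|\le E:=\eps^{-4}$. The first two identities and \eqref{coercive} give
\[
  M'^2\,\le\,C\bigl(EMB+E^2B^2+\tau M^2\bigr)\,,
\]
and the third one gives $M\le CE(M'+\tau M+B)$. Since $E^2\tau\ll1$, we
conclude that $M\le CE^3B$. This proves the case $j=0$.

\step{3}{Derivatives} By elliptic regularity,
$\|D(m^2\cG\zeta)\|_{H^j}\lesssim\|\zeta\|_{H^{j-1}}$ for $j\ge1$. We treat
this term as a source in the transport equation, use the bounds on the flow
from Lemma~\ref{geo-lem}, and conclude by induction on $j$.
\end{proof}

\subsection{Short three-dimensional waves}\label{sec33}

Vectors are expressed in the frame $(e_r,e_\theta,e_z)$, and $A(X)$ is the
matrix defined by $Ab=(b\cdot\nabla)U_*$. Along a trajectory of $U_*$, the
wave vector $k$ and the amplitude $b$ of a short wave obey
\begin{equation}\label{Kelvin}
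  k'=-A^Tk\,,\qquad b'=-Ab+2\,\frac{k\cdot Ab}{|k|^2}\,k\,.
\end{equation}
The product $k\cdot b$ is conserved. We first study \eqref{Kelvin} at the
stagnation point $X_c$, following \cite{Wa}.

\begin{lem}\label{Floquet-lem}
At $X_c$ there is a periodic solution $k(s)$ of the first equation in
\eqref{Kelvin}, with $k_\theta=1/\rho(X_c)$ and $|k|\le C$, and a number
$\mu$ with $C^{-1}\beta\eps^2\le\mu\le C\beta\eps^2$, such that the following
holds. The propagator of the second equation from time $s'$ to time
$s\ge s'$ has norm at most $C(1+s-s')e^{\mu(s-s')}$, and there is a real
solution $b_*\perp k$ with $C^{-1}\le e^{-\mu s}|b_*(s)|\le C$.
\end{lem}

\begin{proof}
At $X_c$ one has $Ae_\theta=0$, $Ae_r=-\alpha_1e_z$ and $Ae_z=\alpha_2e_r$,
where $\alpha_1=-\partial_R^2\Psi_*/\rho$ and
$\alpha_2=-\partial_Z^2\Psi_*/\rho$ are both close to $1/(8\pi)$. Put
$\varpi_c=\sqrt{\alpha_1\alpha_2}$ and
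$e=(\alpha_1-\alpha_2)/(\alpha_1+\alpha_2)$. By Lemma~\ref{strain-lem}, $|e|$
is comparable to $\beta\eps^2$. We choose the solution for which $k_\theta$ is
constant and
\[
  k_r=c\sqrt{\alpha_1}\cos\varpi_cs\,,\qquad k_z=-c\sqrt{\alpha_2}\sin\varpi_cs\,,
  \qquad c^2(\alpha_1+\alpha_2)=6k_\theta^2\,.
\]
Then $|k|^2=k_\theta^2(4+3e\cos2\varpi_cs)$.

Assume that $b\perp k$, and let $d=k\cdot Ab$. Since $A^2=-\varpi_c^2$ on the
meridian plane, we have $k\cdot A^2b=\varpi_c^2k_\theta b_\theta$, and
\eqref{Kelvin} gives
\[
  |k|^2b_\theta'=2k_\theta d\,,\qquad
  (|k|^2d)'=-2\varpi_c^2k_\theta|k|^2b_\theta\,.
\]
The map $b\mapsto(b_\theta,d)$ is uniformly invertible on $k^\perp$, because
the meridian block of $A$ is close to a multiple of the rotation by $\pi/2$.
In the variable $\tau=\varpi_cs$, the function $x=|k|^2b_\theta$ satisfies
Hill's equation
\[
  \frac{{\rm d}^2x}{{\rm d}\tau^2}+\frac{4+12e\cos2\tau}{4+3e\cos2\tau}\,x=0\,,
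\]
whose coefficient is $1+\frac94e\cos2\tau+\cO(e^2)$. By variation of
constants, the monodromy matrix over $[0,\pi]$ is
\[
  -\begin{pmatrix}1&0\\0&1\end{pmatrix}+\frac{9\pi e}{16}
  \begin{pmatrix}0&1\\1&0\end{pmatrix}+\cO(e^2)\,.
\]
It has real eigenvalues $-\exp(\pm\pi\mu/\varpi_c)$, with
$\mu=\frac9{16}|e|\varpi_c+\cO(e^2)$, and eigenvectors close to $(1,\pm1)$.
This gives the solution $b_*$, and the bound $Ce^{\mu(s-s')}$ for the
propagator on $k^\perp$. In general $b=b^\perp+(k\cdot b)k/|k|^2$, and
$b^\perp$ solves the same equation with a source bounded by $C|k\cdot b|$.
This accounts for the factor $1+s-s'$.
\end{proof}

We now pass to the invariant neighborhood $\cK=\{|Y|\le3\kappa\}$ of $X_c$.
The radius $\kappa$ is a power of $\nu$, to be chosen in Section~\ref{sec4},
which is smaller than a sufficiently high fixed power of $\eps$. Let
$D_s=\partial_s+U_*\cdot\nabla$, acting on each component. Let
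\[
  \Phi_0=\theta/\eps+\widetilde\Phi_0(s,X)\,,\qquad D_s\widetilde\Phi_0=0\,,
  \qquad\widetilde\Phi_0(0,X)=k_r(0)R\,,
\]
with $k$ as in Lemma~\ref{Floquet-lem}. The gradient $k_0=\nabla\Phi_0$ has
azimuthal component $1/\rho$ and satisfies $D_sk_0=-A^Tk_0$. By
Lemma~\ref{geo-lem} all its derivatives are $\lesssim1$, and
$|k_0(s,X)-k(s)|\lesssim\kappa$ on $\cK$.

Waves are described by {\em profiles}, which depend on $(s,X)$ and on a fast
variable $y\in\R/2\pi\mathbb{Z}$. We write $\langle\cdot\rangle$ for the mean
in $y$, and $\partial_y^{-1}$ for the primitive with zero mean. We use the
norms
\[
  [g]_j=\max_{i+|\gamma|+l\le j}\kappa^{i+|\gamma|}\sup
  |\partial_s^i\partial_X^\gamma\partial_y^lg|\,,
\]
and we define $[g]_j^\mu$ in the same way with the weight $e^{\mu(S-s)}$ under
the supremum.

\begin{prop}\label{wave-prop}
\emph{(a)} Let $g,d$ be smooth profiles with zero mean, which vanish for
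$|Y|\ge2\kappa$ and for $s\le1/2$. The system
\begin{equation}\label{wave-lin}
  D_sw+Aw+k_0\,\partial_yq=g\,,\qquad k_0\cdot\partial_yw=d
\end{equation}
has a solution $(w,q)$ with the same properties, depending linearly on
$(g,d)$, such that
$[w]_j^\mu+[q]_j^\mu\lesssim\kappa^{-1}([g]_{j+1}^\mu+[d]_{j+1}^\mu)$.

\emph{(b)} There are profiles $w^0,q^0,g^0$ with the same properties, which
solve \eqref{wave-lin} with $g=g^0$ and $d=0$, and whose norms
$[\,\cdot\,]_j^\mu$ are $\lesssim1$. The source $g^0$ vanishes for $s\ge1$.
For $S-1\le s\le S$ and $|Y|\le\kappa$ one has $w^0=b\cos y$, with
$b\perp k_0$ and $C^{-1}\le|b|\le C$.
\end{prop}

\begin{proof}
Consider the second equation in \eqref{Kelvin}, with $k=k_0$, along the
trajectory that starts from $X_0\in\cK$. Its coefficients have derivatives
$\lesssim1$ with respect to $X_0$, so they differ from those at $X_c$ by
$\lesssim\kappa$. Using Duhamel's formula and Lemma~\ref{Floquet-lem}, we find
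that its propagator differs from the one at $X_c$ by
$\lesssim\kappa\,e^{\mu(s-s')}$. Differentiating Duhamel's formula, we see
that the propagator and all its derivatives with respect to $X_0$ are
$\lesssim e^{\mu(s-s')}$.

To prove (a), we subtract $|k_0|^{-2}k_0\,\partial_y^{-1}d$ from $w$. This
costs one derivative, hence a factor $\kappa^{-1}$, and reduces the problem
to $d=0$. We then set
\[
  \partial_yq=|k_0|^{-2}\,k_0\cdot(g-2Aw)\,.
\]
The first equation in \eqref{wave-lin} becomes the amplitude equation in
\eqref{Kelvin}, with the projection of $g$ on $k_0^\perp$ as a source. Its
solution with zero initial data satisfies $k_0\cdot w=0$. The derivatives in
$X$ and $y$ are estimated by Duhamel's formula and Lemma~\ref{geo-lem}, and
the time derivatives are then given by the equation. Supports are preserved
because $|Y|$ is constant along trajectories.

To prove (b), let $b$ solve the amplitude equation, with initial value the
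projection of $e^{-\mu S}b_*(0)$ on $k_0^\perp$. Then
$|b-e^{-\mu S}b_*|\lesssim\kappa\,e^{\mu(s-S)}$ on $\cK$. We take
\[
  w^0=\bigl(1-\chi(2s)\bigr)\,\chi(|Y|/\kappa)\,b\cos y\,,\qquad
  \partial_yq^0=-2|k_0|^{-2}\,k_0\cdot Aw^0\,.
\]
The source $g^0$ is the term produced by differentiating $\chi(2s)$.
\end{proof}

\section{Construction of the oscillating solution}\label{sec4}

This section contains the proofs of Theorem~\ref{main} and
Corollary~\ref{lin-cor}. Given $\alpha$ and $N$, we set
\[
  \delta=\nu^{\alpha/8}\,,\qquad \kappa=\delta^{1/p_*}\,,\qquad
  n=\bigl\lceil\eps^{-1}(\delta/\nu)^{1/2}\bigr\rceil\,,\qquad
  h=\frac1{\eps n}\,,\qquad S=\frac{M_*\ell}\mu\,.
\]
Here $p_*\ge4$ is a universal number and $M_*$ depends only on $N$; both are
fixed below. Note that
\begin{equation}\label{scales}
  h\le\delta\,,\qquad \delta\le\nu h^{-2}\le2\delta\,,\qquad
  \nu^{1/2}\le\delta^3\,,\qquad e^{-\mu S}=\nu^{M_*}\,.
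\end{equation}
Since $\beta=(1-\sigma)\ell/2$, Lemma~\ref{Floquet-lem} shows that
$\eps^2S\le K$, where $K$ does not depend on $\nu$. In particular
$S\le\eps^{-3}$, and $T=t_0+\eps^2S$ belongs to $(t_0,t_0+K]$.

\subsection{The profile equations}\label{sec41}

In core variables we look for a velocity field of the form
\begin{equation}\label{ansatz}
  V+\delta^2w\Big|_{y=\Phi/h}\,,\qquad V=U+\delta^3v\,,\qquad
  \Phi=\Phi_0+\delta^2\phi\,.
\end{equation}
The profile $w$ has zero mean and is supported in $\{|Y|\le2\kappa\}$. The
correction $\phi(s,X)$ to the phase is defined on $\cK$. The field $v$ is
axisymmetric and divergence-free, and is described by its azimuthal vorticity
$\zeta$ and its swirl $\gamma$:
\[
  v=\rho^{-1}\bigl(-\partial_Z\cG\zeta\,e_r+\gamma\,e_\theta
  +\partial_R\cG\zeta\,e_z\bigr)\,.
\]
Since $\Phi/h$ is the sum of $n\theta$ and an axisymmetric function,
\eqref{ansatz} is well defined on $\R^3$.

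We let $\nabla$, $\div$ and $\curl$ act on profiles at fixed $y$, as they act
on axisymmetric fields in $\R^3$, and we put $k=\nabla\Phi$. After the
substitution $y=\Phi/h$, the gradient becomes
$\nabla_h=\nabla+h^{-1}k\,\partial_y$. We denote the corresponding Laplacian
by $\Delta_h$. The divergence of the wave is $d/h$, where
$d=k\cdot\partial_yw+h\div w$. Therefore
\begin{equation}\label{null}
  (w\cdot\nabla_h)w\,=\,W+h^{-1}(\partial_y^{-1}d)\,\partial_yw\,,\qquad
  W:=(w\cdot\nabla)w-(\partial_y^{-1}\div w)\,\partial_yw\,.
\end{equation}
No negative power of $h$ appears in $W$. This is why the amplitude $\delta^2$
can be much larger than the wavelength $h$.

We add to the pressure the oscillating term $\delta^2hq$, and we consider the
system
\begin{align}
  &\partial_s\Phi+V\cdot k=0\qquad\hbox{on }\cK\,,\label{P1}\\
  &\partial_sw+(V\cdot\nabla)w+(w\cdot\nabla)V+k\,\partial_yq+h\nabla q
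  +\delta^2\bigl(W-\langle W\rangle\bigr)-\nu\Delta_hw=g^0\,,\label{P2}\\
  &k\cdot\partial_yw+h\div w=0\,,\label{P3}\\
  &\partial_s\gamma+V\cdot\nabla\gamma-\nu\Bigl(\Delta_X-\frac\eps\rho\,\partial_R\Bigr)\gamma
  +\delta\rho\,\langle W\rangle_\theta=0\,,\label{P4}\\
  &\partial_s\zeta+\Bigl\{\bar\Psi+\delta^3\cG\zeta,\frac\zeta\rho\Bigr\}
  +\chi\bigl(|Y|/\ell\bigr)^2\{\cG\zeta,\bar\xi\}
  -\frac{\delta^3\eps}{\rho^3}\,\partial_Z(\gamma^2)\nonumber\\
  &\hspace{35mm}-\nu\Bigl(\Delta_X\zeta+\eps\,\partial_R\frac\zeta\rho\Bigr)
  +\delta\,(\curl\langle W\rangle)_\theta=0\,.\label{P5}
\end{align}
Equations \eqref{P4} and \eqref{P5} are the swirl and vorticity equations for
$V$ with the force $-\delta^4\langle W\rangle$, after subtraction of the
equations for $U$ and division by $\delta^3$. The only modification is the
cut-off in \eqref{P5}, which keeps $\zeta$ supported in $\cD'$. It removes a
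term of size $\cO(\nu^\infty)$, since $\bar\xi$ has Gaussian decay.

\subsection{Approximate solution of the profile equations}\label{sec42}

Let $\bz=(w,q,\phi,\gamma,\zeta)$, and define
\[
  [\bz]_j=[w]_j^\mu+[q]_j^\mu+[\phi]_j+[\gamma]_j+[\zeta]_j\,.
\]
We require that $w,q,\gamma$ be supported in $\{|Y|\le2\kappa\}$, that
$\zeta$ be supported in $\cD'$, that these four functions vanish for
$s\le1/2$, and that $w,q$ have zero mean in $y$.

\begin{prop}\label{iter-prop}
There is a universal choice of $p_*$ with the following property. Given
$j_*,I\in\N$, there is $\sigma_0<1$ such that, if $\sigma\in(\sigma_0,1)$, if
$J$ is large enough, and if $\nu$ is small enough, one can find $\bz$ with
\[
  \bigl[\bz-(w^0,q^0,0,0,0)\bigr]_{j_*}\,\le\,2\delta^{1/2}
\]
that solves \eqref{P1}--\eqref{P5} up to errors whose norm $[\,\cdot\,]_{j_*}$
is at most $\delta^{I/2}$.
\end{prop}

\begin{proof}
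\step{1}{The linear part} After division by $\delta^2$, equation \eqref{P1}
reads
\[
  D_s\phi=-\delta^{-2}(U-U_*)\cdot k-\delta\,v\cdot k\,.
\]
We write the whole system as $\cT\bz=\mathbf{g}+\cF(\bz)$, where $\mathbf{g}$
contains only the source $g^0$. The linear operator $\cT$ is block diagonal.
It acts on $(w,q)$ by the left-hand side of \eqref{wave-lin}, on $\phi$ and
$\gamma$ by $D_s$, and on $\zeta$ by the left-hand side of \eqref{mean-lin}.
By Proposition~\ref{wave-prop}(b), the vector $\bz^0=(w^0,q^0,0,0,0)$
satisfies $\cT\bz^0=\mathbf{g}$ and $[\bz^0]_j\lesssim1$.

We measure right-hand sides in the same norms as the unknowns, with the
weight $e^{\mu(S-s)}$ for \eqref{P2} and \eqref{P3}. Solving with zero
initial data defines a right inverse of $\cT$, and
\begin{equation}\label{Tinv}
  [\cT^{-1}\mathbf{r}]_j\,\lesssim\,\kappa^{-2}[\mathbf{r}]_{j+2}\,.
\end{equation}
For $(w,q)$ this is Proposition~\ref{wave-prop}(a). For $\phi$ and $\gamma$
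it follows from Lemma~\ref{geo-lem}. For $\zeta$ we use
Proposition~\ref{mean-prop} and the embedding $H^2\subset L^\infty$, and we
obtain the time derivatives from the equation, each of them costing one
derivative in $X$. The same embedding gives
$[\cG\zeta]_j\lesssim\kappa^{-2}[\zeta]_{j+2}$ on $\cD$.

\step{2}{The remaining terms} The map $\cF$ is a polynomial of degree at most
three in $\bz$, $\cG\zeta$ and their derivatives up to order three, combined
with the operations $\langle\cdot\rangle$ and $\partial_y^{-1}$. Each of its
terms contains one of the following factors:
\begin{gather*}
  \delta\,,\quad h\,,\quad\nu\,,\quad\nu h^{-1}\,,\quad\nu h^{-2}\,,\quad
  \delta^{-2}(U-U_*)\,,\\
  \nabla(\bar\Psi-\Psi_*)\,,\quad
  \chi(|Y|/\ell)^2\,\nabla\bar\xi-m^2\nabla\Psi_*\,,
\end{gather*}
or a derivative of one of them. Assume that $J$ is so large that
$\eps^{J-1}\le\delta$. By \eqref{frozen}, \eqref{Arnold-rel} and
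\eqref{scales}, all these factors are $\lesssim\delta$ together with their
derivatives. The other coefficients and their derivatives are $\lesssim1$.

Every term of $\cF$ in \eqref{P2} and \eqref{P3} contains $w$ or $q$, so it
carries the exponential weight, and it has zero mean. Every term in
\eqref{P4} contains $\gamma$ or $w$. Every term in \eqref{P5} is supported in
$\cD'$, and vanishes at times when $w,\gamma,\zeta$ vanish. So $\cT^{-1}\cF$
preserves the conditions imposed on $\bz$. By Leibniz' rule and \eqref{Tinv},
there is a universal integer $C_*$ such that
\begin{equation}\label{Lip}
\begin{split}
  [\cT^{-1}\cF(\bz)]_j&\lesssim\delta\kappa^{-C_*}\bigl(1+[\bz]_{j+C_*}\bigr)^3\,,\\
  [\cT^{-1}(\cF(\bz)-\cF(\bz'))]_j&\lesssim\delta\kappa^{-C_*}
  \bigl(1+[\bz]_{j+C_*}+[\bz']_{j+C_*}\bigr)^2[\bz-\bz']_{j+C_*}\,.
\end{split}
\end{equation}
The same bounds hold without $\cT^{-1}$. We fix $p_*=2C_*+10$.

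\step{3}{Iteration} Let $\bz^{i+1}=\bz^0+\cT^{-1}\cF(\bz^i)$ for $0\le i<I$.
Only the norms of order at most $j_*+(I+2)C_*$ are needed. Hence the symbol
$\lesssim$ hides a factor $\eps^{-c}$, with $c$ depending only on $j_*$ and
$I$. Since $\eps=\nu^{(1-\sigma)/2}$, while $\kappa$ does not depend on
$\sigma$, we can choose $\sigma_0$ so that $\eps^{-c}\le\kappa^{-1/2}$ for all
$\sigma\in(\sigma_0,1)$. This choice can also be made to meet the smallness
assumption on $\kappa$ in Section~\ref{sec33}. Then \eqref{Lip} gives, by
induction,
\[
  [\bz^{i+1}-\bz^i]_j\,\le\,\delta^{(i+1)/2}\qquad\hbox{for }j\le j_*+(I-i)C_*\,.
\]
We take $\bz=\bz^I$. The error in the equations is
$\cF(\bz^{I-1})-\cF(\bz^I)$, and its norm is at most $\delta^{I/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sec43}

\step{1}{The solution on $[t_0,T]$} Let $\bz$ be given by
Proposition~\ref{iter-prop}, with $j_*=2N+10$ and with $I$ so large that
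$\delta^{I/2}\le\nu^{M_*}$. Let $\tilde w$ be the field $w|_{y=\Phi/h}$, and
let $\mathbb{P}$ be the Leray projection. We define $u$, in core variables,
by
\[
  u\,=\,V+\delta^2\,\mathbb{P}\tilde w\,.
\]
This field is smooth and divergence-free, and it coincides with $u^J$ for
$s\le1/2$. We define $f$ as its residual in \eqref{NS}, up to a gradient. By
\eqref{null} and \eqref{P1}--\eqref{P5}, the difference $f-f^J$ is the sum of
the following terms.
\begin{itemize}
\item The seed $\delta^2g^0$. It is $\lesssim e^{-\mu S}=\nu^{M_*}$, because
it vanishes for $s\ge1$.
\item The error in \eqref{P2}, and the errors in \eqref{P1} and \eqref{P3}
multiplied by $h^{-1}\partial_yw$, as in \eqref{null}.
\item The error in \eqref{P4}, and the field obtained by the Biot-Savart law
from the error in \eqref{P5} and from the term removed by the cut-off.
\item Terms containing $\tilde w-\mathbb{P}\tilde w=\nabla\Delta^{-1}\div\tilde w$.
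Here $\div\tilde w$ is compactly supported, and equals $h^{-1}$ times the
error in \eqref{P3}.
\end{itemize}
We return to the original variables. Each derivative in $x$ or $t$ then costs
at most $\nu^{-1}$, provided $\sigma_0$ is close to $1$. By Sobolev's
embedding, the norm of $f-f^J$ that appears in \eqref{force} is therefore at
most $\nu^{M_*-C_N}$, where $C_N$ depends only on $N$. We fix
$M_*=C_N+2N+1$. This determines $I$, and then $\sigma_0$.

Given $\sigma\in(\sigma_0,1)$, we have $\sqrt{\nu t}\le2\nu^{(1-\sigma)/2}$
for $t\le T$. By \eqref{fJ}, if $J$ is large enough, the corresponding norm
of $f^J(t)$ is at most $\nu^{N+1}(\nu t)^N$ on $(0,T]$. Thus \eqref{force}
holds on $[t_0,T]$.

\step{2}{The solution on $(0,t_0]$} Let $g=\bar u-u^J$ and
$\chi_1=\chi(t/t_1)$, where $0<t_1<t_0/2$. We set $u=u^J+\chi_1g$. This field
equals $\bar u$ for $t\le t_1$ and $u^J$ for $t\ge2t_1$. It solves \eqref{NS}
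with
\[
  f\,=\,(1-\chi_1)f^J+\chi_1'\,g-\chi_1(1-\chi_1)(g\cdot\nabla)g\,.
\]
If $J$ is large compared to $N$, Proposition~\ref{glue-prop} shows that the
last two terms are $\cO(t_1^{N+1})$ in the norm of \eqref{force}. They are
supported in $[t_1,2t_1]$. The constant depends on $\nu$, but we are free to
choose $t_1$ as small as we wish once $\nu$ is fixed. So \eqref{force} holds
on $[0,T]$.

\step{3}{The lower bounds} We use core variables again. For $S-1\le s\le S$
and $|Y|\le\kappa$, Propositions~\ref{wave-prop}(b) and \ref{iter-prop} give
\[
  \tilde w=b\cos(\Phi/h)+o(1)\,,\qquad
  \curl u=-\frac{\delta^2}h\Bigl((k_0\times b)\sin(\Phi/h)+o(1)\Bigr)\,,
\]
where $|b|$ and $|k_0\times b|$ are bounded from below. In the second formula
we used that $\curl V=\cO(1)$ and $\delta^2/h\to\infty$. As $w$ has zero mean,
$u^\sharp=\delta^2\mathbb{P}\tilde w$, and $\mathbb{P}\tilde w-\tilde w$ is
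negligible by Step~1.

In the original variables the velocity is multiplied by $\eps^{-1}$ and the
vorticity by $\eps^{-2}$. The volume element is
$\eps^2\rho\dd X\dd\theta$, and ${\rm d}t=\eps^2{\rm d}s$. Integrating over
$\{|Y|\le\kappa\}$, and using $\|\nabla u\|_{L^2}=\|\curl u\|_{L^2}$, we
obtain
\[
  \|u^\sharp(T)\|_{L^2}\ge c\,\delta^2\kappa\,,\qquad
  \|\curl u(T)\|_{L^1}\ge c\,\frac{\delta^2\kappa^2}h\,,\qquad
  \nu\int_{T-\eps^2}^T\|\nabla u\|_{L^2}^2\dd t\ge c\,\frac{\nu}{h^2}\,\delta^4\kappa^2\,.
\]
Since $\kappa^2\ge\delta^{1/2}$, $h^{-1}\ge(\delta/\nu)^{1/2}$ and
$\delta^8=\nu^\alpha$, these inequalities imply \eqref{response} when $\nu$
is small. \qed

\subsection{Proof of Corollary~\ref{lin-cor}}\label{sec44}

We apply Theorem~\ref{main} with $\alpha=1/2$, with $N$ to be chosen in terms
of $L$, and with any admissible $\sigma$. For small $\nu$ we have $T<1/\nu$,
so that $\Theta(t):=\nu^2t\le\nu$ on $[0,T]$. Assume that the conclusion of
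the corollary fails. Then $\|\Sigma(t,t')\|\le\Theta(t')^{-L}$ for
$0<t'<t\le T$.

The difference $g=u-\bar u$ vanishes for small times. It satisfies
$\|\nabla^2g\|_{L^\infty}\le\Theta^{-C_1}$ for small $\nu$, with $C_1$
universal. For $\bar u$ this follows from the bound
$\|\bar u\|_{L^\infty}\le C(\nu t)^{-3/4}$ and the usual smoothing estimates
for bounded mild solutions, and for $u$ it then follows from the
construction. The Gagliardo-Nirenberg inequality gives
$\|\nabla g\|_{L^\infty}\le C\|g\|_{L^2}^{2/7}\|\nabla^2g\|_{L^\infty}^{5/7}$.
By Duhamel's formula and \eqref{force},
\[
  \|g(t)\|_{L^2}\,\le\,\int_0^t\Theta(t')^{-L}\Bigl(\Theta(t')^N
  +C\,\Theta(t')^{-C_1}\|g(t')\|_{L^2}^{9/7}\Bigr)\dd t'\,.
\]
Let $L_1=4(L+C_1+3)$ and $N\ge L_1+L+2$. As long as
$\|g\|_{L^2}\le\Theta^{L_1}$, the right-hand side is at most
$Ct\,\Theta(t)^{L_1+2}\le\frac12\Theta(t)^{L_1}$. By continuity,
$\|g(T)\|_{L^2}\le\nu^{L_1}$. But $\bar u$ is axisymmetric, so
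$\|g(T)\|_{L^2}\ge\|u^\sharp(T)\|_{L^2}\ge\nu^{1/2}$. This is a
contradiction. \qed

\section{Appendix}\label{sec5}

We give here the proof of Lemma~\ref{op-lem}.

\medskip\noindent{\bf (a)} The operator $m_0\cN m_0$ is symmetric and
Hilbert-Schmidt. On the angular mode $l\ge1$ it acts on radial profiles with
the positive kernel
\[
  \frac1{2l}\,m_0(r)\,m_0(r')\,\min\Bigl(\frac r{r'},\frac{r'}r\Bigr)^l\,.
\]
Since $\cN\nabla G=\nabla\Psi_0$ and $\nabla G=m_0^2\nabla\Psi_0$, the
components of $m_0\nabla\Psi_0$ are eigenfunctions with $l=1$ and eigenvalue
$1$. Their radial profile does not change sign. By the Perron-Frobenius
theorem, the operator for $l=1$ has norm $1$, and the eigenvalue $1$ is
simple. For $l\ge2$ the kernel is at most half of that for $l=1$, so the norm
is at most $1/2$.

\medskip\noindent{\bf (b)} It is clear that $\Lambda$ annihilates radial
functions and the derivatives of $G$. The function $\Lambda\eta$ has zero
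angular mean, and its first moments vanish because $H_0$ is symmetric and
$m_0\varpi_0X\in\ker H_0$. Conversely, let $g\in(1-\Pi)\cZ$, and put
$g_1=-\varpi_0^{-1}\partial_\vartheta^{-1}g\in\cZ$. For $\eta=m_0a$ with zero
angular mean, the equation $\Lambda\eta=g$ is equivalent to $H_0a=g_1/m_0$.
The right-hand side is orthogonal to $\ker H_0$ precisely because the first
moments of $g$ vanish. So there is a solution $a\in L^2$. The identity
$\eta=g_1+m_0^2\cN\eta$ and elliptic regularity show that $\cN\eta\in\cS_*$,
hence $\eta\in\cZ$. By (a), $\eta$ is unique up to derivatives of $G$, and
exactly one choice belongs to $(1-\Pi)\cZ$.

\medskip\noindent{\bf (c)} Mehler's formula
\[
  e^{\tau\cL}(Gg)(X)\,=\,G(X)\int_{\R^2}
  g\bigl(e^{-\tau/2}X+\sqrt{1-e^{-\tau}}\,X'\bigr)\,G(X')\dd X'
\]
shows that polynomial bounds on $g$ and its derivatives are preserved,
uniformly in $\tau\ge0$. So $\int_0^\infty e^{-j\tau/2}e^{\tau\cL}\dd\tau$
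maps $\cZ$ into itself, and it is the inverse of $j/2-\cL$.

\medskip\noindent{\bf (d)} In $\cY^0$ the operator $-\cL$ is self-adjoint,
nonnegative, and conjugate to a harmonic oscillator, and $\cY^k$ is the
domain of $(1-\cL)^{k/2}$. The operator $\Lambda$ is skew-symmetric in
$\cY^0$ by \cite[Lemma~4.8]{GW}, and it is bounded from $\cY^{k+1}$ to
$\cY^k$. By the Lax-Milgram lemma, the equation
$\Lambda\eta+\nu(j/2-\cL)\eta=g$ has a unique solution in $\cY^1$, and
$\|\eta\|_{\cY^1}\le C\nu^{-1}\|g\|_{\cY^0}$. The equation also gives
\[
  \|\eta\|_{\cY^{k+2}}\,\le\,C\nu^{-1}\bigl(\|g\|_{\cY^k}+\|\eta\|_{\cY^{k+1}}\bigr)\,,
\]
and we conclude by induction on $k$. \qed

\end{document}
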